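\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Pol}{\mathscr{P}}
\newcommand{\Eq}{\mathfrak{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Thermalization for the Ginzburg--Landau equation]{Thermalization and enhanced ergodicity for the weakly dissipative stochastic complex Ginzburg--Landau equation on the two-dimensional sphere}
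\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Complex Ginzburg--Landau equation; inviscid limit; invariant measure; enhanced dissipation; nonlinear Schr\"odinger equation; Wick product}

\begin{abstract}
We study the renormalized complex Ginzburg--Landau equation on $\Sp$ with a defocusing nonlinearity of any degree, dissipation $\mu$, space-time white noise of size $\sqrt\mu$, and a non-equilibrium drift as strong as the dissipation. We prove that, whatever the drift, the invariant measure converges in total variation to the complex $\Phi^{2(m+1)}_2$ measure as $\mu\to0$, and that it is approached at an exponential rate $\gamma(\mu)\gg\mu$. Both statements hold at every positive value of the coupling constant, and both are false for the linear equation. They follow from a rigidity theorem for the Wick ordered nonlinear Schr\"odinger equation on $\Sp$: constants are the only conserved quantities, and the only eigenfunctions of its Liouville operator, that have finite Dirichlet energy with respect to the Gibbs measure.
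\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the limit $\mu\downarrow0$ in the stochastic complex Ginzburg--Landau equation
\begin{equation}\label{SCGL}
\partial_tu=-(\ii+\mu)\big(Du+F(u)\big)+\mu\,b(u)+\sqrt{2\mu}\,\xi,\qquad t>0,\ x\in\Sp .
\end{equation}
Here $D=1-\Delta$, $\xi$ is a complex space-time white noise, and
\begin{equation*}
F(u)=\sum_{j=1}^{m+1}j\,c_j:\!|u|^{2j-2}u\!:\,,\qquad m\ge1,\quad c_j\in\mathbb R,\quad c_{m+1}>0,
\end{equation*}
is a Wick ordered polynomial. The drift $b:H^{-s}(\Sp)\to L^2(\Sp)$ is any globally Lipschitz map, where $0<s\le\frac14$ is fixed. It may represent an external force, or extra damping or pumping of some of the modes. Neither $F$ nor $b$ depends on $\mu$.

When $b=0$, the complex $\Phi^{2(m+1)}_2$ measure $\rho$ (see \eqref{gibbs}) is invariant. A general $b$ drives the system out of equilibrium, and it has the same size as the dissipation. One might therefore expect the invariant measure to remember $b$ as $\mu\to0$, and relaxation to take a time of order $1/\mu$. This is what happens when $F=0$. For example, if $b(u)$ is $-\theta$ times the spatial mean of $u$, with $\theta>0$, then for every $\mu$ the constant mode has variance $1/(1+\theta)$ instead of $1$, and it relaxes at rate $(1+\theta)\mu$.

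In the nonlinear case the Hamiltonian part of \eqref{SCGL}, namely the Schr\"odinger equation
\begin{equation}\label{NLS}
\ii\partial_tu=Du+F(u),
\end{equation}
has a long time in which to move energy between the modes. Statistical mechanics predicts that it restores thermal equilibrium. This prediction is a form of the ergodic hypothesis for \eqref{NLS}, which is open. We prove a weak form of ergodicity for \eqref{NLS}, and we show that it is enough.

Our starting point is the work of Chen, Chen and Liu \cite{CCL}. They proved unique ergodicity on the torus for large $\mu$, and they left open the explicit form of the invariant measure and exponential ergodicity. We treat these two questions for \eqref{SCGL} in the opposite regime, where dispersion dominates dissipation.

\subsection{Main results}

We work with solutions whose law at each time $t$ has a density $h_t\in L^2(\rho)$ (Definition \ref{def:sol}). For every $\mu>0$ and every initial density $h_0\in L^2(\rho)$ there is exactly one such solution (Proposition \ref{prop:gwp}). We prove three things:
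\begin{enumerate}
\item the inviscid limit of the invariant measures of \eqref{SCGL} exists and equals $\rho$;
\item \eqref{SCGL} is exponentially ergodic, at a rate much larger than $\mu$;
\item \eqref{NLS} has no non-constant conserved quantity of finite Dirichlet energy.
\end{enumerate}

\begin{theorem}[Thermalization]\label{thm:therm}
For all sufficiently small $\mu>0$, equation \eqref{SCGL} has exactly one invariant probability measure of the form $h^\mu\rho$ with $h^\mu\in L^2(\rho)$. Moreover,
\[
\lim_{\mu\to0}\|h^\mu-1\|_{L^2(\rho)}=0 .
\]
\end{theorem}

\begin{theorem}[Enhanced ergodicity]\label{thm:enh}
There is a function $\gamma(\mu)$ with $\gamma(\mu)/\mu\to\infty$ as $\mu\to0$ such that, for all small $\mu$, every solution of \eqref{SCGL} satisfies
\begin{equation}\label{rate}
\|h_t-h^\mu\|_{L^2(\rho)}\le e^{\pi/2-\gamma(\mu)t}\,\|h_0-h^\mu\|_{L^2(\rho)},\qquad t\ge0 .
\end{equation}
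Conversely, if $b=0$, then \eqref{rate} can hold for all solutions only if $\gamma(\mu)\le C\mu\log(1/\mu)$.
\end{theorem}

Let $\A$ be the Liouville operator of \eqref{NLS}, that is, differentiation along its vector field. Let $\mathbb H^1$ be the space of $f\in L^2(\rho)$ whose weak gradient satisfies $\int\|\nabla f\|^2_{L^2(\Sp)}\dd\rho<\infty$. Both are defined precisely in Section \ref{sec:sobolev}.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $f\in\mathbb H^1$ be complex-valued and let $\omega\in\mathbb R$. If
\begin{equation}\label{eigen}
\int f\,(\A g+\ii\omega g)\dd\rho=0
\end{equation}
for every polynomial $g$ in finitely many modes, then $f$ is constant.
\end{theorem}

In particular, $\rho$ is the only stationary solution of the Liouville equation whose density lies in $\mathbb H^1$. No smallness, largeness or genericity is assumed on the coefficients $c_j$. By contrast, the linear equation conserves the modulus of every mode.

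The idea of the proof is the following. All geodesics of $\Sp$ are closed, so the linear flow conserves many quadratic forms. Among them is the energy that the waves of frequency about $K$ carry along a given family of great circles. Changing this energy changes the Wick constant felt by the low modes by an \emph{even function} $\beta(x)$. Each dyadic shell contributes the same amount to the Wick constant, so this effect does not fade as $K\to\infty$. On the other hand, a function of finite Dirichlet energy can hardly depend on these energies. Hence a conserved $f\in\mathbb H^1$ must Poisson commute with the variation $W_\beta$ of the Hamiltonian, for every even $\beta$ (Proposition \ref{prop:weights}). We then let $\beta$ depend on the high modes of $u$, and recover $\nabla f$ as a Wick contraction. The margin in this last step is narrow: the proof closes because $\sum_K1/\log K$ diverges over dyadic $K$.

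\begin{remark}
We point out what is not proved.
\begin{enumerate}
\item Theorem \ref{thm:rigid} says nothing about conserved quantities that are merely measurable. Some regularity is necessary, because the renormalized mass $\int:\!|u|^2\!:$ is conserved. Its Dirichlet energy diverges only logarithmically, and this is the source of the upper bound in Theorem \ref{thm:enh}.
\item The sphere is essential in Lemma \ref{lem:funk}. On a flat torus the same construction yields only constant $\beta$, and we do not know whether the three theorems hold there.
\item The proofs use compactness. They give no rate in Theorem \ref{thm:therm} and no rate for the divergence of $\gamma(\mu)/\mu$.
\end{enumerate}
\end{remark}

\subsection{Existing results in literature}

The solution theory for the singular equation rests on the method of Da Prato and Debussche \cite{DPD}. It was developed on the torus by Trenberth \cite{Tr} and in \cite{CCL}, and on compact surfaces by Robert and Zine \cite{RZ}. For the real equation, exponential ergodicity is due to Tsatsoulis and Weber \cite{TW}. In all these works the dissipation is fixed. Zine \cite{Z} proved that, for the cubic equation on the torus at equilibrium, trajectories converge to those of \eqref{NLS} on bounded time intervals as $\mu\to0$. Our results concern stationary states and times that diverge as $\mu\to0$.

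The inviscid limit of invariant measures was studied by Kuksin and Shirikyan \cite{KS} for noise that is smooth in space. They showed that limit points exist and are invariant under the Schr\"odinger flow; see also \cite{Sh}. Averaging methods describe the limit when the Hamiltonian part is integrable or the nonlinearity vanishes together with the dissipation \cite{KP,Ku}. We know of no earlier result that identifies the limit, out of equilibrium, for a non-integrable dispersive equation at fixed coupling. In our setting the high modes of the white noise act as a heat reservoir, and Theorem \ref{thm:therm} says that the nonlinearity brings every mode into equilibrium with it.

Gibbs measures for Schr\"odinger equations go back to \cite{LRS}. In two dimensions their invariance was proved on the torus by Bourgain \cite{Bo} and by Deng, Nahmod and Yue \cite{DNY}. Oh and Thomann \cite{OT} constructed stationary weak solutions on compact surfaces. We do not need a flow for \eqref{NLS}. Ammari and Sohinger \cite{AS} characterized Gibbs measures by the KMS condition, which is stronger than stationarity. The resonances that we exploit were identified in \cite{BCLST} as an obstruction to nonlinear smoothing on $\Sp$.

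The link between fast relaxation and the absence of $H^1$ eigenfunctions is due to Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ}. See \cite{FHPS} for spectral gaps, and \cite{BCG} for invariant measures of passive scalars. Section \ref{sec:erg} adapts this principle, using Wei's resolvent estimate \cite{Wei}. The main new step is Theorem \ref{thm:rigid}, which verifies its hypothesis for a nonlinear Hamiltonian PDE.

Section \ref{sec:prelim} collects facts about Wick products and $\mathbb H^1$. Section \ref{sec:rigid} proves Theorem \ref{thm:rigid}. Section \ref{sec:gwp} constructs the dynamics, and Section \ref{sec:erg} proves Theorems \ref{thm:therm} and \ref{thm:enh}. Two Gaussian computations are deferred to Appendix \ref{app}.

\section{Preliminary: Wick products and Gibbs measure}\label{sec:prelim}

\subsection{Wick products}

We regard $\HH=L^2(\Sp;\mathbb C)$ as a real Hilbert space, with product $v\cdot w=\re\int\bar vw$ and norm $\|v\|$. Multiplication by $\ii$ in $\HH$ is denoted by $\J$, to distinguish it from the imaginary unit in the values of $f$. Let $\pi_n$ be the projection onto spherical harmonics of degree $n$. Its kernel is $\frac{2n+1}{4\pi}P_n(x\cdot y)$, where $P_n$ is the Legendre polynomial, and $D\pi_n=\lambda_n\pi_n$ with $\lambda_n=n^2+n+1$. The letters $K,L,N$ denote dyadic integers. We set
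\[
\Pi_N=\sum_{n\le N}\pi_n,\qquad E_N=\Pi_N\HH,\qquad Q_1=\Pi_1,\qquad Q_K=\Pi_K-\Pi_{K/2},\qquad S_t=e^{-\ii tD}.
\]

Let $\PP$ be the law on $H^{-s}$ of the complex Gaussian field $u$ with $\EE[u\otimes\bar u]=D^{-1}$ and $\EE[u\otimes u]=0$. It is invariant under $S_t$. We write $\|\cdot\|_p$ for the $L^p(\PP)$ norm of scalar, vector or operator valued functions, always with $p<\infty$. We write $v^{:p,q:}$ for the Wick product $:\!v^p\bar v^q\!:$ of a Gaussian field $v$. Implicit constants never depend on $K,L,N,\tau$ or $\mu$, except in the proof of Proposition \ref{prop:gwp}, where $\mu$ is fixed.

Let $\Pol$ be the union of the finite sums of Wiener chaoses. Convergence in $\Pol$ means convergence in $L^2(\PP)$ with bounded degree. By hypercontractivity \cite{Ja}, all $L^p(\PP)$ norms are equivalent in bounded degree, also for Hilbert-valued variables. Products, and derivatives along a fixed $E_K$, are continuous operations on $\Pol$. The limits $u^{:p,q:}=\lim_N(\Pi_Nu)^{:p,q:}$ exist in every $L^r(\PP;H^{-\epsilon})$ with $\epsilon>0$; see \cite{OT}.

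\begin{lemma}\label{lem:wick}
Let $K,N\ge2$.
\begin{enumerate}
\item Let $A_1,\dots,A_j$ be complex-linear contractions that commute with $D$, with $A_1\Pi_K=0$. Let $\Theta(x)$ be the Wick product of $j$ factors, the $i$-th of which is $A_iu(x)$ or its conjugate. Then, for $\psi\in\HH$,
\[
\Big\|\int\psi\,\Theta\Big\|_p\lesssim K^{-1}(\log K)^{(j-1)/2}\|\psi\| .
\]
\item $\big\|\sup_x|\Pi_Nu(x)|\big\|_p\lesssim\log N$.
\item If $Z$ is an $\HH$-valued function of $\Pi_Nu$, then
\[
\Big\|\int Z\,\big(u^{:k,l:}-(\Pi_Nu)^{:k,l:}\big)\Big\|_p\lesssim N^{-1}(\log N)^{k+l}\|Z\|_{2p}.
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. We define
\[
W_N=\int\sum_jc_j(\Pi_Nu)^{:j,j:},\qquad F_N=\Pi_N\sum_jjc_j(\Pi_Nu)^{:j,j-1:},\qquad V_N=\sum_jj^2c_j(\Pi_Nu)^{:j-1,j-1:},
\]
and we denote their limits by $W$, $F$ and $V$. Note that $\nabla W_N=2F_N$. We have $W_N\ge-C(\log N)^{m+1}$, and $\|W-W_N\|_2\lesssim N^{-1/2}$ by Lemma \ref{lem:wick}. From these two facts Nelson's argument (see \cite{OT}) gives $e^{-W_N}\to e^{-W}$ in every $L^p(\PP)$. The Gibbs measures are the probability measures
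\begin{equation}\label{gibbs}
\dd\rho_N\propto e^{-W_N}\dd\PP,\qquad\dd\rho\propto e^{-W}\dd\PP .
\end{equation}
We write $\|\cdot\|_\rho$ for the norm of $L^2(\rho)$, and similarly for $\rho_N$. Both are bounded by $C\|\cdot\|_4$.

\subsection{Functions of finite Dirichlet energy}\label{sec:sobolev}

A \emph{cylinder polynomial} is a real polynomial in $\Pi_Ku$, for some $K$. A \emph{cylinder field} is a smooth $E_K$-valued function of $\Pi_Ku$ whose derivatives of all orders grow at most polynomially. For such $g$ and $Z$ we put
\[
\A g=-\nabla g\cdot\J(Du+F),\qquad\delta Z=\dv Z-2(Du+F)\cdot Z .
\]
The operators $\A_N$ and $\delta_N$ are defined in the same way with $F_N$ in place of $F$.

\begin{definition}
A function $f\in L^2(\rho)$ belongs to $\mathbb H^1$ if there is $\nabla f\in L^2(\rho;\HH)$ such that
\begin{equation}\label{ibp}
\int\nabla f\cdot Z\dd\rho=-\int f\,\delta Z\dd\rho
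\end{equation}
for all cylinder fields $Z$. For complex $f$ this is required of the real and imaginary parts, and all formulas are extended linearly.
\end{definition}

By continuity, \eqref{ibp} also holds for $E_K$-valued fields with components in $\Pol$. We use the Hamiltonian vector field $X_g=-\frac12\J\nabla g$ and the antisymmetric bracket $\{f,g\}=\nabla f\cdot X_g$. For a cylinder polynomial $g$ and $w\in\Pol$,
\begin{equation}\label{divX}
\delta X_g=\A g,\qquad\delta(wX_g)=w\A g-\{g,w\}.
\end{equation}

\begin{lemma}\label{lem:const}
If $f\in\mathbb H^1$ and $\nabla f=0$, then $f$ is constant.
\end{lemma}

\begin{proof}
Given $(1-\Pi_K)u$, the variable $W$ is a polynomial on $E_K$ with gradient $2\Pi_KF$. So the conditional law of $\Pi_Ku$ under $\rho$ has a smooth positive density. In \eqref{ibp}, take for $Z$ a compactly supported field on $E_K$ multiplied by a function of finitely many higher modes. It follows that $f$ has zero distributional gradient on almost every fibre. Thus $f$ does not depend on $\Pi_Ku$, for any $K$. Kolmogorov's zero-one law for $\PP$ finishes the proof.
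\end{proof}

Let $H^1(\rho_N)$ be the completion of $C_c^\infty(E_N)$ for the norm $(\|f\|_{\rho_N}^2+\|\nabla f\|_{\rho_N}^2)^{1/2}$. It contains the polynomials on $E_N$.

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item For every $a>0$ there is $C_a$, independent of $N$, such that for all $f\in H^1(\rho_N)$,
\[
a\int\|\Pi_Nu\|^2_{H^{-s}}|f|^2\dd\rho_N\le2\|\nabla f\|^2_{\rho_N}+C_a\|f\|^2_{\rho_N}.
\]
\item Let $N_n\to\infty$ and let $f_n$ be bounded in $H^1(\rho_{N_n})$. There are a subsequence and $f\in\mathbb H^1$ such that $\|f_n\|_{\rho_{N_n}}\to\|f\|_\rho$, and such that $\int f_n\Theta_n\dd\rho_{N_n}\to\int f\Theta\dd\rho$ whenever $\Theta_n\to\Theta$ in $L^4(\PP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the classical entropy argument of Federbush and Gross \cite{Fe,Gr}. Let $r_N=(\dd\rho_N/\dd\PP)^{1/2}$ and $g=fr_N$. Let $\nabla'=(2D)^{-1/2}\nabla$ be the gradient in standard Gaussian coordinates, and let $\mathsf N$ be the number operator. Since $r_N\nabla'f=\nabla'g+\frac12g\nabla'W_N$, the Gaussian logarithmic Sobolev inequality gives
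\[
2\|\nabla f\|^2_{\rho_N}\ge4\|\nabla'f\|^2_{\rho_N}\ge4\|\nabla'g\|_2^2+2\EE\big[|g|^2\,\mathsf NW_N\big]\ge2\Ent_\PP(|g|^2)+2\EE\big[|g|^2\,\mathsf NW_N\big].
\]
Put $U=a\|\Pi_Nu\|^2_{H^{-s}}-2\mathsf NW_N$. We claim that $\EE e^U$ is bounded in $N$. Let $M_N=\int(\Pi_Nu)^{:1,1:}$. The variable $2\mathsf NW_N-aM_N$ has the same form as $W_N$, so Nelson's bound applies to it. Up to a bounded constant, $M_N-\|\Pi_Nu\|^2_{H^{-s}}$ equals $\sum_k\kappa_k(|z_k|^2-1)$, where the $z_k$ are independent standard complex Gaussians, $\kappa_k\ge0$ and $\sum\kappa_k^2\lesssim1$. All its negative exponential moments are therefore bounded, and the claim follows from the Cauchy--Schwarz inequality.

Adding the entropy inequality $\EE[U|g|^2]\le\Ent_\PP(|g|^2)+\|g\|_2^2\log\EE e^U$, we obtain
\begin{equation}\label{ent}
\Ent_\PP(|g|^2)+a\int\|\Pi_Nu\|^2_{H^{-s}}|f|^2\dd\rho_N\le2\|\nabla f\|^2_{\rho_N}+C_a\|f\|^2_{\rho_N}.
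\end{equation}

(2) By \eqref{ent}, the functions $g_n=f_nr_{N_n}$ have uniformly integrable squares. We have $\nabla g_n=r_{N_n}\nabla f_n-g_nF_{N_n}$, and $F_N$ is bounded in $L^2(\PP;H^{-1/2})$. Hence $\|D^{-1/4}\nabla g_n\|_1\lesssim1$. The Gaussian Poincar\'e inequality in $L^1$ gives
\[
\big\|g_n-\EE[g_n|\Pi_Ku]\big\|_1\lesssim\|(1-\Pi_K)\nabla'g_n\|_1\lesssim K^{-1/2}.
\]
For fixed $K$, the functions $\EE[g_n|\Pi_Ku]$ are precompact in $L^1(\PP)$ by Rellich's theorem. So a subsequence of $g_n$ converges in $L^1(\PP)$, and hence in $L^2(\PP)$. Write the limit as $fr$, where $r=\lim r_N$. This gives both convergence statements. Along a further subsequence, $r_{N_n}\nabla f_n$ converges weakly in $L^2(\PP;\HH)$. Passing to the limit in $\int\nabla f_n\cdot Z\dd\rho_{N_n}=-\int f_n\,\delta_{N_n}Z\dd\rho_{N_n}$ shows that $f\in\mathbb H^1$.
\end{proof}

\section{Rigidity of the Schr\"odinger dynamics}\label{sec:rigid}

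Throughout this section, $f$ and $\omega$ are as in Theorem \ref{thm:rigid}, and $\phi$ is a fixed cylinder polynomial. By \eqref{ibp} and \eqref{divX}, the hypothesis \eqref{eigen} reads
\begin{equation}\label{eigen2}
\int\Eq(g)\dd\rho=0,\qquad\text{where}\quad\Eq(g):=\{f,g\}-\ii\omega fg .
\end{equation}
Put $\epsilon_K=\sum_{L\le K}(L/K)\|Q_L\nabla f\|_\rho$. Young's convolution inequality gives $\sum_K\epsilon_K^2<\infty$, whereas $\sum_{K\ge2}1/\log K=\infty$. Hence there is a sequence of dyadic $K$ along which
\begin{equation}\label{goodK}
\epsilon_K\sqrt{\log K}\to0 .
\end{equation}
From now on $K\to\infty$ along this sequence, and $K$ is so large that $\phi$ depends only on $\Pi_{K/2}u$.

\subsection{Resonant quadratic forms}

Fix a real spherical harmonic $\beta$ of even degree $l$, and define
\[
B=\sum_{K/2<n\le K}\pi_n\,\beta\,\pi_n,\qquad H_B=u\cdot BDu-\EE[u\cdot BDu].
\]
The operator $B$ is self-adjoint and commutes with $D$ and $\J$. Moreover, $B=Q_KB$ and $\|B\|\le\sup|\beta|$. In particular, the linear flow conserves $H_B$.

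\begin{lemma}\label{lem:funk}
We have $\EE[\overline{Bu(x)}\,u(x)]=\kappa_K\beta(x)$, where the real numbers $\kappa_K$ converge to some $\kappa>0$.
\end{lemma}

\begin{proof}
The left side equals $\sum_n\lambda_n^{-1}\int\pi_n(x,y)^2\beta(y)\dd y$. By the Funk--Hecke formula this is $\kappa_K\beta(x)$, with
\[
\kappa_K=\sum_{K/2<n\le K}\frac{2n+1}{4\pi\lambda_n}\int_{-1}^1P_l(t)\,\frac{2n+1}2P_n(t)^2\dd t .
\]
The coefficients in the three-term recurrence for the normalized Legendre polynomials tend to $\frac12$. So the moments of $\frac{2n+1}2P_n^2\dd t$ tend to those of the arcsine law, and the integral tends to
\[
\frac1\pi\int_0^\pi P_l(\cos\theta)\dd\theta=4^{-l}\binom l{l/2}^2>0 .
\]
Finally, $\sum_{K/2<n\le K}\frac{2n+1}{4\pi\lambda_n}\to\frac{\log2}{2\pi}$.
\end{proof}

\subsection{The energy flux}

We next show that $f$ does not see the rate of change of $H_B$. The vector field that represents this rate has size $(\log K)^m$, which is too large for \eqref{goodK}. A short time average removes the loss.

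\begin{lemma}\label{lem:average}
For $8m+4\le K\le N$ and $0<\tau\le\frac12$,
\[
\Big\|\frac1\tau\int_0^\tau Q_KS_{-t}F_N(S_tu)\dd t\Big\|_p\lesssim\Big(\log\frac1\tau\Big)^m .
\]
\end{lemma}

The proof is in Appendix \ref{app}.

\begin{proposition}\label{prop:flux}
$\int f\phi\,\A H_B\dd\rho\to0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} The operators $\J B$ and $\J BD^2$ are antisymmetric, and $2F$ is a gradient. Hence $\J BF$ is divergence free, $F\cdot\J BF=0$ and $BDu\cdot\J Du=0$. Therefore
\[
\A H_B=-2BDu\cdot\J F=\delta(\J BF).
\]
Let $N=K^3$ and $R=-\J BF_N$. Lemma \ref{lem:wick}(3) gives $\|\Pi_K(F-F_N)\|_p\to0$. Since $\nabla\phi\cdot\J BF=0$, formula \eqref{ibp} yields
\begin{equation}\label{flux1}
\int f\phi\,\A H_B\dd\rho=\int\phi\,\nabla f\cdot R\dd\rho+o(1).
\end{equation}

\textbf{Step 2.} We replace $R$ by its time average. For $0<\tau\le\frac12$ define the following polynomial vector fields on $E_N$:
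\[
R_t(u)=S_{-t}R(S_tu),\qquad\bar R=\frac1\tau\int_0^\tau R_t\dd t,\qquad Y=\int_0^\tau\Big(1-\frac t\tau\Big)R_t\dd t .
\]
They take values in $Q_K\HH$. They are divergence free, because $R_t=-\frac12\J B\nabla(W_N\circ S_t)$. Let a prime denote the differential, measured in the operator norm of $\HH$. By Lemma \ref{lem:wick}(2) and the invariance of $\PP$ under $S_t$,
\begin{equation}\label{crude}
\|F_N\|_p+\|F_N'\|_p\lesssim(\log K)^{2m+1},\qquad\|Y\|_p+\|Y'\|_p\lesssim\tau(\log K)^{2m+1}.
\end{equation}

Write $[X,Y]=Y'X-X'Y$, and let $X=-\J(Du+F_N)$ on $E_N$. We have $[-\J Du,R_t]=\partial_tR_t$, so $[-\J Du,Y]=\bar R-R$. Consequently the field $Z:=[X,\phi Y]+\ii\omega\phi Y$ satisfies
\begin{equation}\label{Zfield}
\big\|Z-\phi(\bar R-R)\big\|_p=\big\|\phi[-\J F_N,Y]+(\A_N\phi+\ii\omega\phi)Y\big\|_p\lesssim\tau(\log K)^{4m+2}.
\end{equation}

We apply \eqref{eigen} to
\[
g=\delta_N(\phi Y)=-2\phi\,(D\Pi_Ku+F_N)\cdot Y .
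\]
By \eqref{crude}, $\|\nabla g\|_p\lesssim K^2(\log K)^C$. The operator $\delta_N$ is the divergence with respect to $\rho_N$, and $\delta_NX=0$. Hence $\A_Ng=\delta_N[X,\phi Y]$, and
\[
\A g+\ii\omega g=\delta Z+2Z\cdot(F-F_N)-\nabla g\cdot\J(F-F_N).
\]
Both $Z$ and $\nabla g$ are $E_N$-valued functions of $\Pi_Nu$. By Lemma \ref{lem:wick}(3), the last two terms are $O(N^{-1}K^2(\log K)^C)=o(1)$ in $L^4(\PP)$. Thus \eqref{eigen} and \eqref{ibp} give $\int\nabla f\cdot Z\dd\rho\to0$.

\textbf{Step 3.} Choose $\tau=(\log K)^{-4m-3}$. By \eqref{Zfield} and Step 2, we may replace $R$ by $\bar R$ in \eqref{flux1}. Lemma \ref{lem:average} and \eqref{goodK} then give
\[
\Big|\int\phi\,\nabla f\cdot\bar R\dd\rho\Big|\lesssim\|Q_K\nabla f\|_\rho\,(\log\log K)^m\to0 .\qedhere
\]
\end{proof}

\subsection{Variation of the Wick constant}

For a real polynomial $\beta$ on $\Sp$, put $W_\beta=\int\beta V$ and $W_{\beta,K}=\int\beta V_K$. Up to sign, $W_\beta$ is the derivative of $W$ when the Wick constant is changed by a multiple of $\beta(x)$. The next proposition is the weak form of the identity $\{f,W_\beta\}=0$.

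\begin{proposition}\label{prop:weights}
If $\beta$ is even, then $\int W_\beta\,\Eq(\phi)\dd\rho=0$ for every cylinder polynomial $\phi$.
\end{proposition}

\begin{proof}
By linearity we may assume that $\beta$ is a harmonic of even degree. Let $G=\A\phi+\ii\omega\phi\in\Pol$. We apply \eqref{eigen} to $g=\phi H_B$. By Proposition \ref{prop:flux},
\begin{equation}\label{GH}
\int fG\,H_B\dd\rho\to0 .
\end{equation}
Write $\mathcal Dw=\nabla w\cdot Bu$. We have $\dv(Bu)=2\EE[u\cdot BDu]$, so $\delta(Bu)=-2H_B-\mathcal DW$. Applying \eqref{ibp} to the field $G\,Bu$, we get
\begin{equation}\label{GH2}
2\int fG\,H_B\dd\rho=\int G\,\nabla f\cdot Bu\dd\rho+\int f\,(\mathcal DG-G\,\mathcal DW)\dd\rho .
\end{equation}
Since $\|Bu\|_p\lesssim1$, the first term on the right is $O(\|Q_K\nabla f\|_\rho)=o(1)$.

We now compute $\mathcal DW=2\re\int\overline{Bu}\,F$. By the product formula for Wick products and Lemma \ref{lem:funk},
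\[
\overline{Bu}\;u^{:j,j-1:}=\;:\!\overline{Bu}\,u^j\bar u^{j-1}\!:+\;j\,\kappa_K\beta\,u^{:j-1,j-1:}.
\]
The integral of the first term tends to zero by Lemma \ref{lem:wick}(1). Hence $\mathcal DW\to2\kappa W_\beta$ in $\Pol$.

Next, $G=-\nabla\phi\cdot\J Du+\ii\omega\phi+\{\phi,W\}$. The operator $\mathcal D$ annihilates functions of $\Pi_{K/2}u$ and commutes with derivatives along $E_{K/2}$. So $\mathcal DG=\{\phi,\mathcal DW\}\to2\kappa\{\phi,W_\beta\}$ in $\Pol$. Since $\kappa>0$, \eqref{GH} and \eqref{GH2} imply
\[
\int f\,\big(\{\phi,W_\beta\}-W_\beta\A\phi-\ii\omega W_\beta\phi\big)\dd\rho=0 .
\]
By \eqref{divX} and \eqref{ibp}, the left side equals $\int W_\beta\,\Eq(\phi)\dd\rho$.
\end{proof}

We have $\Eq(gw)=w\,\Eq(g)+g\{f,w\}$. Taking $w=W_{\beta,K}$, and using \eqref{eigen2} and Proposition \ref{prop:weights}, we obtain the exact identity
\begin{equation}\label{key}
\int g\,\{f,W_{\beta,K}\}\dd\rho=\int(W_\beta-W_{\beta,K})\,\Eq(g)\dd\rho .
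\end{equation}
It holds for every $K$, every even $\beta$ and every cylinder polynomial $g$.

\subsection{Proof of Theorem \ref{thm:rigid}: Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\psi$ be a complex spherical harmonic. We will show that
\begin{equation}\label{goal}
\int\phi\,\nabla f\cdot\J\psi\dd\rho=0 .
\end{equation}
Cylinder polynomials are dense in $L^2(\rho)$. So \eqref{goal} gives $\nabla f=0$, and Lemma \ref{lem:const} completes the proof.

\textbf{Step 1.} We choose a random even function. Let $Q$ be the sum of the $\pi_n$ with $K/2<n\le K$ and $n$ of the same parity as $\psi$. Let $Q^+$ be the sum of the $\pi_n$ with $n\le K/2$ even. Put $z=Qu$ and $v=Q^+u$. Their variances do not depend on $x$, and
\[
\sigma:=\EE|z(x)|^2\to\frac{\log2}{4\pi},\qquad\ell:=\EE|v(x)|^2\sim\frac{\log K}{4\pi}.
\]
Define
\[
a=\ell^{2-2m}\,\re(\bar\psi z)\,v^{:m-1,m-1:}.
\]
For large $K$ this is a real even polynomial on $\Sp$ of degree at most $(m+1)K$. Expand $a=\sum_\beta a_\beta\beta$ in a real orthonormal basis of the even harmonics of these degrees. Each $a_\beta$ is a polynomial in $\Pi_Ku$. We apply \eqref{key} to $g=\phi a_\beta$ and sum over $\beta$. This gives
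\begin{equation}\label{three}
\int\phi\,\nabla f\cdot Z_1\dd\rho=\int\phi\,\nabla f\cdot Z_2\dd\rho+\int\Big(\int_{\Sp}a\,(V-V_K)\Big)\Eq(\phi)\dd\rho,
\end{equation}
where
\[
Z_1=\sum_\beta a_\beta X_{W_{\beta,K}},\qquad Z_2=\sum_\beta(W_\beta-W_{\beta,K})X_{a_\beta}.
\]
The last term of \eqref{three} tends to zero by Lemma \ref{lem:wick}(3). Note that $\phi\,\nabla f\,\frac{\dd\rho}{\dd\PP}\in L^{4/3}(\PP;\HH)$. So in the other two terms we may pass to weak limits in $L^4(\PP;\HH)$.

\textbf{Step 2.} We show that $Z_2$ does not contribute. Let $r=\sum_\beta(W_\beta-W_{\beta,K})\beta$. Then
\[
Z_2=-\tfrac12\ell^{2-2m}\J Q\big(r\psi\,v^{:m-1,m-1:}\big)-(m-1)\ell^{2-2m}\J Q^+\big(r\re(\bar\psi z)\,v^{:m-1,m-2:}\big),
\]
where the second term is absent if $m=1$. The difference $V-V_K$ is a sum of Wick products of at most $2m$ factors, one of which has all its frequencies above $K$. Also $\sum_\beta\beta(x)^2\lesssim K^2$. Hence Lemma \ref{lem:wick}(1) gives $\|r(x)\|_p\lesssim\ell^{m-1/2}$.

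It follows that the first term of $Z_2$ is $O(\ell^{1/2})$ in $L^p$. It takes values in $Q_K\HH$, so it contributes $O(\epsilon_K\ell^{1/2})=o(1)$ to \eqref{three}. The second term is $O(1)$ in $L^p$. Its conditional expectation given $\Pi_Ku$ vanishes, because $\EE[r|\Pi_Ku]=0$. So it tends weakly to zero.

\textbf{Step 3.} We identify the contribution of $Z_1$. Let
\[
G_K=\sum_jj^2(j-1)c_j(\Pi_Ku)^{:j-1,j-2:}=c_*(\Pi_Ku)^{:m,m-1:}+\cdots,\qquad c_*=m(m+1)^2c_{m+1}.
\]
Then $X_{W_{\beta,K}}=-\J\Pi_K(\beta G_K)$, and so
\[
Z_1=-\J\Pi_K(aG_{K/2})-\J\Pi_K\big(a(G_K-G_{K/2})\big).
\]

We have $aG_{K/2}=\re(\bar\psi z)U$, where $U$ is independent of $z$ and $\|U(x)\|_p\lesssim\ell^{1/2}$. The covariance operator of $z$ has norm $O(K^{-2})$. Summing over a real orthonormal basis $\{e\}$ of the harmonics in $Q_L\HH$, we find
\[
\EE\|Q_L(aG_{K/2})\|^2\lesssim K^{-2}\sum_e\EE\int e^2|U|^2\lesssim(L/K)^2\ell .
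\]
By hypercontractivity, the first term of $Z_1$ contributes $O(\epsilon_K\ell^{1/2})=o(1)$ to \eqref{three}.

Now expand $G_K-G_{K/2}$ by the binomial formula for Wick products. Every term has at most $2m-2$ factors $\Pi_{K/2}u$. Hence $a(G_K-G_{K/2})$, evaluated at $x$, is a polynomial with bounded coefficients in the Gaussian variables
\[
z(x),\qquad Q_Ku(x),\qquad\ell^{-1/2}v(x),\qquad\ell^{-1/2}\Pi_{K/2}u(x)
\]
and their conjugates. These variables have bounded variances, and their covariances with any fixed mode of $u$ tend to zero, uniformly in $x$. So $a(G_K-G_{K/2})$ is bounded in $L^p(\PP;\HH)$, and by Wick's formula its covariance with each cylinder polynomial tends to zero. It therefore converges weakly to the limit of its mean. Since $a(x)$ lies in the chaos of order $2m-1$, only the leading term of $G_K$ contributes to the mean:
\[
\EE\big[a(G_K-G_{K/2})\big]=\tfrac12\,c_*\,m!\,(m-1)!\,\sigma\,\psi\longrightarrow c\,\psi,\qquad c>0 .
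\]
Thus the left side of \eqref{three} tends to $-c\int\phi\,\nabla f\cdot\J\psi\dd\rho$, while the right side tends to zero. This proves \eqref{goal}.
\end{proof}

\section{Global well-posedness}\label{sec:gwp}

\subsection{Galerkin approximation}

Consider on $E_N$ the stochastic differential equation
\begin{equation}\label{galerkin}
\partial_tu=-(\ii+\mu)(Du+F_N(u))+\mu\Pi_Nb(u)+\sqrt{2\mu}\,\Pi_N\xi .
\end{equation}
In this context we identify $\rho_N$ with its marginal on $E_N$. The generator $\mathcal L$ of \eqref{galerkin} satisfies
\begin{equation}\label{form}
-\int f\,\mathcal Lg\dd\rho_N=\mathfrak q(f,g):=\int\Big(\frac\mu2\nabla f\cdot\nabla g+\{f,g\}-\mu f\,b\cdot\nabla g\Big)\dd\rho_N .
\end{equation}
The bracket $\{f,\bar f\}$ is purely imaginary, and $\|b(u)\|\lesssim1+\|u\|_{H^{-s}}$. So Lemma \ref{lem:compact}(1), with $a$ large, gives a constant $C_0$ independent of $\mu$ and $N$ such that
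\begin{equation}\label{coercive}
\re\mathfrak q(f,\bar f)\ge\frac\mu4\|\nabla f\|^2_{\rho_N}-C_0\mu\|f\|^2_{\rho_N}.
\end{equation}
Thus $\mathfrak q$ is a closed sectorial form on $H^1(\rho_N)$.

Since $u\cdot\J(Du+F_N)=0$ and $u\cdot F_N$ is bounded below on $E_N$, we have $\mathcal L\|u\|^2\le C_{\mu,N}(1+\|u\|^2)$. So \eqref{galerkin} does not explode. Its transition semigroup is the semigroup of $\mathfrak q$, because both are the increasing limit of the semigroups killed outside large balls. Let $T^N_t=e^{t\mathcal L^*}$ be the adjoint semigroup on $L^2(\rho_N)$, which evolves densities. It preserves positivity and the integral, and by \eqref{coercive}
\begin{equation}\label{growth}
\|T_t^Nh\|_{\rho_N}\le e^{C_0\mu t}\|h\|_{\rho_N}.
\end{equation}

\subsection{Removal of the cutoff}

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{SCGL} is a continuous adapted $H^{-s}$-valued process with the following two properties. The law of $u(t)$ is $h_t\rho$, with $\|h_t\|_\rho$ locally bounded on $[0,\infty)$. The time-integrated equation holds when tested against spherical harmonics.
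\end{definition}

The first property ensures that $F(u(t))$ is defined.

\begin{proposition}\label{prop:gwp}
Let $\mu>0$. For every probability density $h_0\in L^2(\rho)$ there is a solution with initial law $h_0\rho$. Solutions are pathwise unique and unique in law. If probability densities $h_0^N$ are bounded in $L^2(\rho_N)$ and $h_0^N\rho_N\to h_0\rho$ weakly, then the corresponding solutions of \eqref{galerkin} converge in law to this solution.
\end{proposition}

\begin{proof}
Approximating $h_0$ by bounded cylinder functions, we find densities $h_0^N$ on $E_N$ with
\begin{equation}\label{strong}
h_0^N(\dd\rho_N/\dd\PP)^{1/2}\to h_0(\dd\rho/\dd\PP)^{1/2}\quad\text{in }L^2(\PP).
\end{equation}
So sequences as in the statement exist. Take any of them, and let $u^N$ solve \eqref{galerkin}. By \eqref{growth}, all moments of $u^N(t)$ and $F_N(u^N(t))$ in $H^{-s/2}$ are bounded, uniformly in $N$ and locally uniformly in $t$. The equation then bounds the $p$-th moment of $\|u^N(t)-u^N(t')\|_{H^{-3}}$ by $C|t-t'|^{p/2}$. By interpolation and Kolmogorov's criterion, the laws of $u^N$ are tight in $C([0,\infty);H^{-s})$.

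The bound \eqref{growth} passes to any limit point, by testing against bounded continuous cylinder functions. It also shows that replacing $F_N(u^N)$ by $F_K(u^N)$ causes an error that vanishes as $K\to\infty$, uniformly in $N\ge K$. Since $F_K$ is continuous, every limit point is a solution.

Let $u$ and $\tilde u$ be two solutions with the same initial value and the same noise, and let $w=\tilde u-u$. Almost surely, all Wick powers of $u$ and $\tilde u$ belong to $L^p_{\rm loc}([0,\infty);H^{-1/4})$ for every $p$. Parabolic smoothing gives $w\in C([0,\infty);H^{3/2})$. The space $H^{3/2}$ is an algebra, and it acts on $H^{-1/4}$ by multiplication. We may therefore pass to the limit in the binomial formula for $(\Pi_Nu+\Pi_Nw)^{:p,q:}$. This gives, for almost every $t$,
\begin{equation}\label{binom}
\tilde u^{:p,q:}=\sum_{i,j}\binom pi\binom qju^{:p-i,q-j:}\,w^i\bar w^j .
\end{equation}
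Consequently, on bounded time intervals,
\[
\|w(t)\|_{H^{3/2}}\le\int_0^t(t-t')^{-7/8}k(t')\|w(t')\|_{H^{3/2}}\dd t'
\]
for a random function $k$ that lies in every $L^p$. Hence $w=0$. The Yamada--Watanabe coupling preserves the law of each of the two solutions, so it applies in our class and gives uniqueness in law. This also proves convergence of the whole sequence.
\end{proof}

Formula \eqref{binom} holds for the same reason when $u$ is replaced by the stationary solution of the linear equation. So our solutions are the renormalized solutions in the sense of Da Prato and Debussche, as in \cite{CCL,RZ}.

\section{Ergodicity}\label{sec:erg}

\subsection{Estimates uniform in the cutoff}

Let $\mathsf L$ be the restriction of $-\mathcal L^*+C_0\mu$ to the functions of mean zero in $L^2(\rho_N)$. This subspace is invariant under $T^N_t$, and $\mathsf L$ is $m$-accretive by \eqref{coercive}. Put
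\[
\Psi(\mu,N)=\inf\big\{\|(\mathsf L-\ii\omega)f\|_{\rho_N}:\ \omega\in\mathbb R,\ f\in\mathrm{Dom}\,\mathsf L,\ \|f\|_{\rho_N}=1\big\}.
\]
Wei's theorem \cite[Theorem 1.3]{Wei} states that every $m$-accretive operator on a Hilbert space satisfies $\|e^{-t\mathsf L}\|\le e^{\pi/2-t\Psi}$, with $\Psi$ defined in this way. So for any two probability densities $h$ and $\tilde h$,
\begin{equation}\label{contraction}
\|T^N_th-T^N_t\tilde h\|_{\rho_N}\le e^{\pi/2-(\Psi(\mu,N)-C_0\mu)t}\,\|h-\tilde h\|_{\rho_N}.
\end{equation}

\begin{proposition}\label{prop:uniform}
Let $\mu\to0$ and $N\to\infty$, with no relation imposed between them. Then $\Psi(\mu,N)/\mu\to\infty$. Moreover, \eqref{galerkin} eventually has a unique invariant probability density $h^{\mu,N}\in L^2(\rho_N)$, and $\|h^{\mu,N}-1\|_{\rho_N}\to0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\mu_n\to0$ and $N_n\to\infty$. Suppose that $f_n\in\mathrm{Dom}\,\mathcal L^*$ and $\omega_n\in\mathbb R$ satisfy
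\begin{equation}\label{quasi}
\|f_n\|_{\rho_{N_n}}=1,\qquad\|(\mathcal L^*+\ii\omega_n)f_n\|_{\rho_{N_n}}=O(\mu_n).
\end{equation}
We claim that $|\int f_n\dd\rho_{N_n}|\to1$.

By \eqref{form}, \eqref{coercive} and \eqref{quasi}, the norms $\|\nabla f_n\|_{\rho_{N_n}}$ are bounded. So any subsequence has a further subsequence with a limit $f\in\mathbb H^1$ as in Lemma \ref{lem:compact}(2), and $\|f\|_\rho=1$. For a cylinder polynomial $g$ we have $\mathcal Lg=\A_{N_n}g+O(\mu_n)\to\A g$ in $L^4(\PP)$. Pairing \eqref{quasi} with $g$ gives
\[
\int f_n\,\mathcal Lg\dd\rho_{N_n}+\ii\omega_n\int f_ng\dd\rho_{N_n}\to0 .
\]
Choosing $g$ with $\int fg\dd\rho\ne0$, we see that $\omega_n$ converges to some $\omega\in\mathbb R$. Hence $f$ satisfies \eqref{eigen}. By Theorem \ref{thm:rigid}, $f$ is a constant of modulus one. This proves the claim.

\textbf{Step 2.} If $\Psi/\mu$ stayed bounded along some sequence, there would be functions of mean zero satisfying \eqref{quasi}. This contradicts Step 1, so $\Psi/\mu\to\infty$.

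Once $\Psi>C_0\mu$, \eqref{contraction} shows that $T^N_t$ is, for large $t$, a strict contraction of the closed set of probability densities in $L^2(\rho_N)$. Its unique fixed point $h^{\mu,N}$ is fixed by the whole semigroup, so $\mathcal L^*h^{\mu,N}=0$. Step 1, applied to $h^{\mu,N}/\|h^{\mu,N}\|_{\rho_N}$ with $\omega_n=0$, shows that $\|h^{\mu,N}\|_{\rho_N}\to1$. Finally, $\|h^{\mu,N}-1\|^2_{\rho_N}=\|h^{\mu,N}\|^2_{\rho_N}-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:therm} and Theorem \ref{thm:enh}: Thermalization and enhanced ergodicity}

\begin{proof}[Proof of Theorems \ref{thm:therm} and \ref{thm:enh}]
\textbf{Step 1.} Let $\gamma(\mu)=\min\{1,\liminf_N\Psi(\mu,N)\}-C_0\mu$. By Proposition \ref{prop:uniform}, $\gamma(\mu)/\mu\to\infty$. Take two initial densities $h_0$ and $\tilde h_0$, and approximate them as in \eqref{strong}. By Proposition \ref{prop:gwp}, and by testing against bounded continuous cylinder functions, \eqref{contraction} passes to the limit:
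\begin{equation}\label{contraction2}
\|h_t-\tilde h_t\|_\rho\le e^{\pi/2-\gamma(\mu)t}\|h_0-\tilde h_0\|_\rho .
\end{equation}

For small $\mu$, the densities $h^{\mu,N}$ are bounded in $L^2(\rho_N)$ as $N\to\infty$. So a subsequence of $h^{\mu,N}\rho_N$ converges weakly to some $h^\mu\rho$, and
\[
\|h^\mu-1\|_\rho\le\limsup_N\|h^{\mu,N}-1\|_{\rho_N}.
\]
The right side tends to zero as $\mu\to0$, by Proposition \ref{prop:uniform}. The measure $h^\mu\rho$ is invariant by Proposition \ref{prop:gwp}. Taking $\tilde h_0=h^\mu$ in \eqref{contraction2} gives \eqref{rate}, and also uniqueness.

\textbf{Step 2.} It remains to prove the upper bound on $\gamma$. Let $b=0$. Then $h^\mu=1$, and the Galerkin densities satisfy $\frac{\dd}{\dd t}\|h_t\|^2_{\rho_N}=-\mu\|\nabla h_t\|^2_{\rho_N}$. Let $M_K=\int(\Pi_Ku)^{:1,1:}$ and $M=\lim M_K$. For $N\ge K$ we have $\A_NM_K=-2\,\Pi_Ku\cdot\J(F_N-F_K)$. By Lemma \ref{lem:wick}(3) and a direct computation,
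\[
\|\A_NM_K\|_4+\|M-M_K\|_4\lesssim K^{-1/2},\qquad\|\nabla M_K\|_4\lesssim\sqrt{\log K}.
\]
We insert these bounds in $\frac{\dd}{\dd t}\int h_tM_K\dd\rho_N=\int(h_t\A_NM_K-\frac\mu2\nabla h_t\cdot\nabla M_K)\dd\rho_N$, integrate in time, and let $N\to\infty$. This yields
\[
\Big|\int(h_t-h_0)M\dd\rho\Big|\lesssim\|h_0\|_\rho\Big((1+t)K^{-1/2}+\sqrt{\mu t\log K}\Big).
\]
Since $M$ is not constant, we can fix $h_0$ with $\int(h_0-1)M\dd\rho\neq0$. Take $K$ of order $\mu^{-2}$ and $t=c/(\mu\log(1/\mu))$, with $c$ small. Then $\|h_t-1\|_\rho$ is bounded below, uniformly for small $\mu$. So \eqref{rate} forces $\gamma(\mu)t\lesssim1$.
\end{proof}

\appendix

\section{Two Gaussian estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:wick}]
(1) Let $\circ$ denote the pointwise product of kernels. On positive semidefinite kernels it is monotone in each factor, and the operator norm satisfies $\|C\circ C'\|\le\|C\|\sup_xC'(x,x)$. Let $C_i$ be the covariance of the $i$-th factor of $\Theta$. By the Wiener--It\^o isometry, and because symmetrization is a contraction, the variance of $\int\psi\Theta$ is at most
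\[
j!\,\|C_1\circ\dots\circ C_j\|\,\|\psi\|^2 .
\]
We have $C_i\le\sum_LQ_LD^{-1}$ and $C_1\le\sum_{L>K}Q_LD^{-1}$. Each $Q_LD^{-1}$ has a real kernel, a bounded diagonal and norm $O(L^{-2})$. We expand the product and group the terms according to the largest $L$. The norm is then at most $C\sum_{L>K}L^{-2}(\log L)^{j-1}\lesssim K^{-2}(\log K)^{j-1}$. Hypercontractivity gives the bound for all $p$.

(2) Bernstein's inequality gives $\sup|\Pi_Nu|\lesssim N^{2/q}\|\Pi_Nu\|_{L^q(\Sp)}$. Also $\|\Pi_Nu(x)\|_q\lesssim\sqrt{q\log N}$. Take $q=p+\log N$.

(3) By the binomial formula, $u^{:k,l:}-(\Pi_Nu)^{:k,l:}$ is a linear combination of the products
\[
(\Pi_Nu)^{:k-i,l-j:}\,(u-\Pi_Nu)^{:i,j:},\qquad i+j\ge1 .
\]
Condition on $\Pi_Nu$ and apply (1) with $\psi=Z\,(\Pi_Nu)^{:k-i,l-j:}$. Then use (2) and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:average}]
\textbf{Step 1.} Let $C_L(t,x,y)$ be the kernel of $Q_LD^{-1}S_t$. Put $\mathsf c_L(t)=\sup_{x,y}|C_L(t,x,y)|$ and $\mathsf c=1+\sum_L\mathsf c_L$. We claim that
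\begin{equation}\label{weyl}
\frac1\tau\int_{-\tau}^\tau\mathsf c(t)^{2m}\dd t\lesssim\Big(\log\frac1\tau\Big)^{2m}.
\end{equation}

We have $C_L=\sum_n\alpha_ne^{-\ii t\lambda_n}P_n(x\cdot y)$, where $n$ runs over the block of $Q_L$. The coefficients $\alpha_n=\frac{2n+1}{4\pi\lambda_n}$ are nonincreasing and $O(1/L)$. In particular $\mathsf c_L\lesssim1$. Laplace's formula
\[
P_n(\cos\theta)=\frac1\pi\int_0^\pi(\cos\theta+\ii\sin\theta\cos\varphi)^n\dd\varphi,
\]
the maximum principle and summation by parts give
\[
\mathsf c_L(t)\lesssim\frac1L\sup_{|\zeta|=1}\ \sup_I\Big|\sum_{n\in I}e^{-\ii t\lambda_n}\zeta^n\Big|,
\]
where $I$ ranges over the subintervals of $[0,L]$. By Weyl differencing, the square of the sum is at most $\sum_{|k|\le L}\min(L+1,|\sin kt|^{-1})$, for all $\zeta$ and $I$. Hence
\[
\int_{-\pi}^\pi\mathsf c_L^2\dd t\lesssim L^{-1}\log(2L)\lesssim L^{-1/2}.
\]
So the norm of $\mathsf c_L$ in $L^{2m}([-\tau,\tau],\dd t/\tau)$ is at most $C\min\{1,(\tau L^{1/2})^{-1/(2m)}\}$. Summing over dyadic $L$ proves \eqref{weyl}.

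\textbf{Step 2.} It suffices to take $p=2$ and to treat one term $(\Pi_Nu)^{:j,j-1:}$ of $F_N$, with $j\le m+1$. Let $C=\sum_{L\le N}C_L$, and let $\mathsf S(t,x,y)$ be the kernel of $Q_KS_t$. By Wick's formula, the second moment in question is a constant multiple of
\[
\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau I(t-t')\dd t\dd t',\qquad I(t)=\iint\big(\overline{\mathsf S}\,C^j\,\overline C^{\,j-1}\big)(t,x,y)\dd x\dd y .
\]
Let $K'$ be the largest dyadic integer with $(2m+1)K'\le K/2$. Split $C=C'+C''$, where $C'=\sum_{L\le K'}C_L$. As a function of $y$, the product $(C')^j(\overline{C'})^{j-1}$ has degree at most $K/2$, so it is orthogonal to $\mathsf S$. Every other term contains a factor $C''$ or its conjugate. By the Cauchy--Schwarz inequality,
\[
|I(t)|\lesssim\mathsf c(t)^{2j-2}\,\|\mathsf S(t)\|_{L^2(\Sp\times\Sp)}\,\|C''(t)\|_{L^2(\Sp\times\Sp)}\lesssim\mathsf c(t)^{2m}\cdot K\cdot K^{-1}.
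\]
The lemma now follows from \eqref{weyl}.
\end{proof}

\end{document}
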